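\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=2.2cm,a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{\textbf{Theorem}}[section]
\newtheorem{lemma}[thm]{\textbf{Lemma}}
\newtheorem{prop}[thm]{\textbf{Proposition}}
\theoremstyle{remark}
\newtheorem{defn}[thm]{\textbf{Definition}}
\newtheorem*{rmk}{\textbf{Remark}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand\M{\mathbb{M}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\cP{\mathcal{P}}
\newcommand\ft{\mathfrak{t}}
\newcommand\ve{\varepsilon}
\newcommand\les{\lesssim}
\newcommand\ges{\gtrsim}
\newcommand\lea{\lessapprox}
\newcommand\dist{\mathrm{dist}}
\newcommand\ftau{\lfloor\tau\rfloor}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\title[Critical regularity on surfaces of revolution]{The critical regularity of the cubic Schr\"odinger equation on surfaces of revolution}
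\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 58J40, 35P20, 42B37}
\keywords{Bilinear Strichartz estimates, critical regularity, surfaces of revolution, decoupling}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical Sobolev regularity $s_c$ for uniform well-posedness of the cubic Schr\"odinger equation on a class of surfaces that are neither flat nor Zoll. On a sphere of revolution with one equator and positive twist, $s_c=1/4$ if the curvature is positive on the equator, and $s_c=1/6$ if it vanishes there to second order. The first case includes all prolate spheroids, and the second includes analytic convex surfaces. Both follow from sharp bilinear Strichartz estimates on unit time intervals. Without the twist condition, we prove the sharp $L^4$ Strichartz exponent on every positively curved sphere of revolution, and show that $1/4\le s_c\le3/8$ there.
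\end{abstract}

\section{Introduction}
Let $(\M,g)$ be a closed Riemannian surface with Laplace-Beltrami operator $\Delta$, and consider
\begin{equation}\label{eq:NLS}
i\partial_tu+\Delta u=\pm|u|^2u,\qquad u(0)=u_0.
\end{equation}
Following Burq, G\'erard, and Tzvetkov \cite{BGT3}, we call \eqref{eq:NLS} \textit{uniformly well-posed} in $H^s$ if, for each bounded subset of $H^s(\M)$, there is $T>0$ such that the map from smooth data in that subset to solutions in $C([-T,T],H^s)$ is defined and uniformly continuous in the $H^s$ norm. The \textit{critical threshold} $s_c(\M)$ is the infimum of the $s\ge0$ with this property.

In 2004 they proved that $s_c\le1/2$ on every surface \cite{BGT2}. Exact values are known in two situations. On flat tori $s_c=0$, by Bourgain \cite{Bo} and Bourgain-Demeter \cite{BD}. On the round sphere $s_c=1/4$, and the upper bound extends to Zoll surfaces \cite{BGT1,BGT3}. In both situations the eigenvalues lie within a bounded distance of the values of a quadratic polynomial. The problem of finding $s_c$ on other surfaces, and of relating it to their geometry, was posed in \cite{BGT3} and again by Guo, Han, and Tacy \cite{GHT}.

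In this paper we solve this problem for an infinite-dimensional class of surfaces of revolution. We work in conformal coordinates and normalise the equator to have radius one.

\begin{defn}\label{def:simple}
A smooth metric on the two-sphere is a \textit{simple surface of revolution of type $k$} if, away from two poles,
$$g=\rho(z)(dz^2+d\theta^2),\qquad z\in\R,\quad\theta\in\T=\R/2\pi\Z,$$
where $\rho'$ vanishes only at $0$, and $1-\rho(z)=az^{2k}+O(|z|^{2k+1})$ with $a>0$. It is \textit{prolate} if $\inf_{0<c<1}\Theta'(c)>0$, where
$$\Theta(c)=\int_{\{\rho>c^2\}}\frac{c\,dz}{\sqrt{\rho(z)-c^2}}.$$
\end{defn}

Type $k$ means that the curvature vanishes to order $2k-2$ on the equator. After scaling, every positively curved sphere of revolution is simple of type $1$. The number $\Theta(c)$ is the longitude that a geodesic gains while passing between the two parallels of radius $c$ which it touches. It is constant on Zoll surfaces, and prolateness is the classical twist condition with a choice of sign. Our main result is the following.

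\begin{thm}[Critical threshold]\label{thm:main}
Let $\M$ be a prolate surface of type $k\in\{1,2\}$. Then \eqref{eq:NLS} is uniformly well-posed in $H^s$ for $s>\frac1{2k+2}$, and it is not uniformly well-posed for $0\le s<\frac1{2k+2}$. In particular, the surfaces
\begin{equation}\label{eq:examples}
\M_{k,b}=\left\{x\in\R^3:x_1^2+x_2^2+(x_3/b)^{2k}=1\right\}
\end{equation}
satisfy
$$s_c(\M_{1,b})=\frac14\quad\text{for }b>1,\qquad\text{and}\qquad s_c(\M_{2,b})=\frac16\quad\text{for }b>2.$$
\end{thm}

To our knowledge these are the first thresholds determined on closed surfaces that are neither flat nor Zoll. Two features stand out.
\begin{enumerate}[(1).]
\item The threshold is set by the equator, where eigenfunctions of frequency $\lambda$ can concentrate in a band of width $\lambda^{-1/(k+1)}$. The twist prevents anything worse from happening elsewhere.
\item The threshold takes a value other than $0$ and $1/4$. An analytic convex sphere can be strictly better for \eqref{eq:NLS} than the round one.
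\end{enumerate}

\subsection*{Bilinear Strichartz estimates}
Say that $f$ has \textit{frequency $\lambda$} if it is a combination of eigenfunctions with eigenvalues in $[\lambda^2,4\lambda^2]$. Suppose that, for all $f$ and $h$ of frequencies $N\ge L\ge1$,
\begin{equation}\label{eq:bil}
\|e^{it\Delta}f\;e^{it\Delta}h\|_{L^2([0,1]\times\M)}\le CL^{s_0}\|f\|_{L^2}\|h\|_{L^2}.
\end{equation}
Then \eqref{eq:NLS} is uniformly well-posed for every $s>s_0$. This is \cite[Theorem 3]{BGT3}, whose proof is a contraction argument that works for either sign. The positive half of Theorem \ref{thm:main} therefore follows from the next result.

\begin{thm}[Sharp bilinear Strichartz estimates]\label{thm:bilinear}
On a prolate surface of type $k\in\{1,2\}$, \eqref{eq:bil} holds for every $s_0>\frac1{2k+2}$. It fails for every $s_0<\frac1{2k+2}$.
\end{thm}

For type $1$, part of the argument needs no twist condition.

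\begin{thm}[Sharp $L^4$ Strichartz estimates]\label{thm:general}
Let $\M$ be any simple surface of type $1$. If $f$ has frequency $\lambda\ge1$, then
\begin{equation}\label{eq:L4}
\|e^{it\Delta}f\|_{L^4([0,1]\times\M)}\le C_\ve\lambda^{\frac18+\ve}\|f\|_{L^2}\quad\text{for all }\ve>0,
\end{equation}
and the exponent $1/8$ cannot be lowered. Moreover \eqref{eq:bil} holds for $s_0>3/8$, and $1/4\le s_c(\M)\le3/8$.
\end{thm}

The universal estimate of \cite{BGT2} has $1/4$ in place of $1/8$. We do not determine $s_c$ for the remaining surfaces of type $1$, such as oblate spheroids, or for types $k\ge3$, and we do not treat $s=s_c$.

In unit time a wave of frequency $\lambda$ travels a distance comparable to $\lambda$, far beyond the reach of a parametrix. We use decoupling twice instead. The first application follows the wave across a short band of latitudes, and relies on the curvature of the local dispersion relation. The second uses the Bohr-Sommerfeld rule, which says that a wave is unchanged by a full oscillation between its extreme parallels. We may therefore average over many such oscillations, and the twist is the curvature of the resulting dispersion relation. The two applications do not fit together exactly near caustics and poles, and we keep track of the loss. A separate argument is needed when the high frequency wave is confined to a band thinner than any available to the low frequency wave.

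\subsection*{Related literature}
The bilinear spectral cluster estimates of \cite{BGT3} were extended to $L^p$ and to quasimodes in \cite{GHT}, and Gan, Zhang, and Zhu \cite{GZZ} have settled the multilinear theory. These estimates give \eqref{eq:bil} on Zoll surfaces because the spectrum lies in narrow clusters. Their exponent $1/4$ is sharp for quasimodes on every surface, whereas Theorem \ref{thm:bilinear} gives $1/6+\ve$ for products of eigenfunctions on prolate surfaces of type $2$.

Huang and Sogge found the sharp $L^q_{t,x}$ Strichartz exponents on Zoll manifolds \cite{HS2}, and logarithmic improvements of the universal estimates in nonpositive curvature \cite{HS1}. On surfaces of revolution, Chabert \cite{Cha} and Chabert-Colin de Verdi\`ere \cite{CC} estimate spectral projectors onto polynomially thin windows. We rely on Colin de Verdi\`ere's description of the joint spectrum \cite{CdV1}.

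The mechanism behind our lower bound is that of \cite{BGT1}, which Thomann \cite{Th} extended to stable nondegenerate closed geodesics. An instability in a different sense, on a torus of revolution, is discussed in \cite{W}. The iteration in Lemma \ref{lem:dec} is a simple case of the method of Pramanik-Seeger \cite{PS} and Beltran-Hickman-Sogge \cite{BHS}. Local conservation laws are used in bilinear estimates by Planchon and Vega \cite{PV}.

\subsection*{Organisation}
Section \ref{sec:loc} reduces $L^4$ norms of solutions to exponential sums over small parts of the joint spectrum. Section \ref{sec:proof} estimates these sums and proves the upper bounds in Theorems \ref{thm:bilinear} and \ref{thm:general}. Section \ref{sec:sharp} proves the lower bounds and verifies the examples. The appendix, Section \ref{sec:app}, contains the facts about eigenvalues, radial eigenfunctions, and decoupling that we use.

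Constants implicit in $\les$, $\approx$, and $O(\cdot)$ may depend on $\M$. The letter $L$ denotes the lowest frequency in the estimate under discussion, and $A\lea B$ means that $A\le C_\ve L^\ve B$ for every $\ve>0$. All estimates are trivial for bounded $L$, so we take $L$ large.

\section{Separation of variables and localisation}\label{sec:loc}
Let $\M$ be simple of type $k\in\{1,2\}$. Smoothness at the poles gives $\rho\approx e^{-2|z|}$ and $|\rho^{(i)}|\les_i\rho$, and $|\rho'|\approx\rho$ for $|z|\ge1$. The joint eigenfunctions of $-\Delta$ and $D_\theta=-i\partial_\theta$ are $e^{im\theta}\psi_p(z)$. Here $p=(\tau,m)$ lies in the joint spectrum, and $\psi_p$ is the bounded real solution of
$$\psi_p''+Q_p\psi_p=0,\qquad Q_p=\tau\rho-m^2,\qquad\int\psi_p^2\rho\,dz=1.$$
We study solutions
$$u=\sum_pb_p\psi_p(z)e^{i(m\theta-\tau t)},\qquad\|b\|_{\ell^2}\le1.$$
We write $\mu=\sqrt\tau$ and $c=m/\mu$. We describe the case $m\ge0$, the other being identical. Estimates valid for all $b$ are invariant under time translation. The norm of $L^q(J)$, for $J\subset\R$, is taken over $[0,1]\times J\times\T$ with the measure $\rho\,dt\,dz\,d\theta$.

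\subsection{Classes and intervals}
If $D_\theta f=mf$, then
\begin{equation}\label{eq:form}
q(f):=\langle(-\Delta-m^2)f,f\rangle=\iint\left(|\partial_zf|^2+m^2(1-\rho)|f|^2\right)dz\,d\theta.
\end{equation}
By scaling, the lowest eigenvalue of $q$ is comparable to $m^{2/(k+1)}$ for $m\ge1$. For dyadic $w\le1$, the \textit{class} $(\lambda,w)$ consists of the $p$ with
$$\lambda\le\mu\le2\lambda,\qquad w/2<(1-c^2)^{1/2k}\le w.$$
On a nonempty class,
$$n:=\lambda w^{k+1}\ges1.$$
A subset of a class with $\lambda\ge L$ is \textit{$L$-localised} if across it $m$ varies by $O(L)$ and $\tau$ by $O(L^2)$, and if $w\ge L^{-3}$ when $k=2$. A whole class with $\lambda=L$ is $L$-localised.

Fix $p$ in the class $(\lambda,w)$. Put $r_p=\max(m,1)/\mu$ and $I_p=\{\rho>r_p^2\}$. We call the endpoints of $I_p$ the turning points, and we let
$$\ell_p=w(nr_p)^{-2/3}\les w$$
be the Airy length. Partition $\R$ into the maximal dyadic intervals $J$ satisfying
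$$|J|\le\ve_0\min\big(w,\ \ell_p+\dist(J,\R\setminus I_p)\big),$$
where $\ve_0$ is a small fixed constant. Each $J$ receives a \textit{label} $\ft=(r,\delta,j)$, in which $\delta=|J|/w$ and $r\le1$ is dyadic.
\begin{itemize}
\item If $\dist(J,\R\setminus I_p)\ge\ell_p$, then $j=0$, and $r$ is a dyadic rounding of $\rho^{1/2}$ at the centre of $J$.
\item Otherwise $|J|\approx\ell_p$. Then $j=1+\lfloor\dist(J,\partial I_p)/|J|\rfloor$, and $r$ is a dyadic rounding of $r_p$.
\end{itemize}
To a label we attach the numbers
\begin{equation}\label{eq:params}
X=\lambda rw^k\delta^{1/2},\qquad\Lambda=X|J|=nr\delta^{3/2},\qquad\alpha=(wr\delta^{1/2})^{-1/2}.
\end{equation}
They are the local frequency in $z$, the number of oscillations on $J$, and the local amplitude. We always have $\Lambda\ges1$, and hence $X\ges1$, while $\Lambda\approx1$ if $j\ge1$. Also $r\ges r_p\ges1/\lambda$, and $\rho\les r^2$ on $J$. If $w$ is small then $r\approx1$. The behaviour of $\rho$ at the equator and at the poles gives
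\begin{equation}\label{eq:Q}
Q_p\approx X^2,\qquad|\tau\rho^{(i)}|\les_iX^2|J|^{-i}\quad(i\ge1)\qquad\text{on }3J,\text{ if }j=0.
\end{equation}
If $j\ge1$, then $|Q_p|\les X^2$ within $O(|J|)$ of the turning points. The next lemma is proved in \S\ref{sec:radial}.

\begin{lemma}\label{lem:radial}
There is $\gamma>0$ such that $|\psi_p|+X^{-1}|\psi_p'|\les\alpha$ on $J$, with the additional factor $e^{-\gamma j}$ if $m\ne0$. If $j=0$, then on $J$
$$\psi_p=X^{1/2}Q_p^{-1/4}\re\big(A_pe^{i\int\sqrt{Q_p}}\big)+O(\alpha/\Lambda),\qquad|A_p|\les\alpha.$$
The function $X^{-1}\psi_p'$ has the same form, with $X^{-1/2}Q_p^{1/4}$ in place of $X^{1/2}Q_p^{-1/4}$.
\end{lemma}

For $m=0$ we have $\rho\les r^2e^{-2\gamma j}$ on $J$, after decreasing $\gamma$. In all cases, therefore,
\begin{equation}\label{eq:omega}
\big(|\psi_p|+X^{-1}|\psi_p'|\big)^4\rho\les\omega_J\alpha^4r^2\ \text{ on }J,\qquad\omega_J:=e^{-\gamma j}r^{-1}\sup_J\rho^{1/2}\les e^{-\gamma j}.
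\end{equation}

Let $u$ have spectrum in one class. Let $u_{\ft,J}$ be the part of $u$ coming from those $p$ whose partition contains $J$ with label $\ft$, and let $b_{\ft,J}$ be its coefficients. Then
\begin{equation}\label{eq:decomp}
u=\sum_\ft u_\ft,\qquad u_\ft=\sum_J\mathbf 1_Ju_{\ft,J},\qquad\sum_J\|b_{\ft,J}\|_{\ell^2}^2\les1.
\end{equation}
The last bound holds because each partition contains $O(1)$ intervals with a given label. The intervals occurring in $u_\ft$ are disjoint.

\subsection{Exponential sums}
Put $e_p=e^{i(m\theta-\ftau t)}$, which is a function on $\T^2$. Distinct $p$ of large frequency give distinct $e_p$, by the gap bound \eqref{eq:gap}. For a set $S$ of such $p$, define
$$\kappa(S)=\sup_{\|b\|_{\ell^2}=1}\Big\|\sum_{p\in S}b_pe_p\Big\|_{L^4(\T^2)}^4.$$
We may always replace $e^{i(m\theta-\tau t)}$ by $e_p$ when proving a bound for all $b$ on $0\le t\le1$. Indeed, expanding $e^{-it(\tau-\ftau)}$ in powers of $t$ gives a convergent series of sums with coefficients bounded by $|b_p|$.

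Suppose that $S$ is cut into $P$ parts $S_i$ according to the integer parts of one or two affine functions of $(\ftau,m)$. Then
\begin{equation}\label{eq:flat}
\kappa(S)\les P\max_i\kappa(S_i).
\end{equation}
To see this, write the sum as $\sum f_i$ and put $x_i=\|f_i\|_4$. Only indices with $i_1+i_2-i_3-i_4=O(1)$ contribute to $\|\sum f_i\|_4^4$. So this quantity is $O(\|x*x\|_{\ell^2}^2)=O(P\|x\|_{\ell^2}^4)$.

\begin{defn}
Let $Y=X\Lambda^{-1/2}$. A subset of a class is a \textit{box} for the label $\ft$ if, for some $z_0$ with $\rho(z_0)\approx r^2$, we have $|Q_p(z_0)|\les X^2$ on it, while $m$ varies by $O(Y)$ and $Q_p(z_0)$ varies by $O(XY)$. Let $\kappa_\ft$ be the supremum of $\kappa$ over $L$-localised boxes.
\end{defn}

\begin{prop}\label{prop:piece}
Let $u$ have $L$-localised spectrum. For every interval $J'$,
\begin{equation}\label{eq:piece}
\|u_{\ft,J}\|_{L^4(J\cap J')}^4\lea\omega_J\,w^{-1}\kappa_\ft\min(1,X|J'|)\,\|b_{\ft,J}\|_{\ell^2}^4.
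\end{equation}
The same bound holds for $X^{-1}\partial_zu_{\ft,J}$.
\end{prop}

\begin{proof}
We treat $u_{\ft,J}$, as the derivative is handled in the same way. Let $S$ be its spectrum, and normalise its coefficients. If $j=0$, let $z_0$ be the left endpoint of $J$. If $j\ge1$, then after splitting $S$ in two we can choose $z_0$ within $O(|J|)$ of a turning point of every $p\in S$. In both cases
$$\rho_0:=\rho(z_0)\approx r^2,\qquad\ftau\rho_0=m^2+O(X^2),\qquad m+X\les\lambda r.$$

\noindent\textbf{Step 1: Biorthogonality.} If $e_{p_1}e_{p_2}=e_{p_3}e_{p_4}$, then $(m_1-m_3)(m_1-m_4)=O(X^2)$. Cut the values of $m$ into intervals $I$ of length $X$. The C\'ordoba-Fefferman argument gives $\|\sum f_I\|_4^2\les\sum\|f_I\|_4^2$ on $\T^2$, for each $z$. By Minkowski's inequality we may assume that $|m-m_0|\le X$ on $S$. The affine coordinates
$$\xi_1=\frac{m-m_0}{X},\qquad\xi_2=\frac{\ftau\rho_0-2m_0m+m_0^2}{X^2}$$
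then map $S$ into a bounded set. Since $Q_p(z_0)=X^2(\xi_2-\xi_1^2)+O(1)$, the points of $S$ in any square of side $\Lambda^{-1/2}$ form a box.

\noindent\textbf{Step 2: Fixed $z$.} By \eqref{eq:flat}, $\kappa(S)\les\Lambda\kappa_\ft$. Together with \eqref{eq:omega} and the identity $\alpha^4r^2|J|=w^{-1}$, this gives \eqref{eq:piece} with the factor $\Lambda|J'\cap J|/|J|\le X|J'|$ in place of the minimum. If $\Lambda\les1$, the proof is complete.

\noindent\textbf{Step 3: Averaging in $z$.} Now let $\Lambda$ be large, so that $j=0$. By Step 2, the error term in Lemma \ref{lem:radial} contributes at most $\Lambda^{-3}w^{-1}\kappa_\ft$. In the main term we replace $\tau$ by $\ftau$ in the phase. The resulting amplitudes have $i$th derivatives $O(\alpha|J|^{-i})$ on $3J$. Cutting them off and expanding in Fourier series, we may assume that they are constants of size $O(\alpha)$.

With $z=z_0+|J|\zeta$, the phase is $\pm\Lambda\phi(\zeta,\xi)$, where $\phi(0,\cdot)=0$ and
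$$\partial_\zeta\phi=\sqrt{\Upsilon-\xi_1^2},\qquad\Upsilon=\xi_2+\Big(\frac{\rho(z)}{\rho_0}-1\Big)\Big(\xi_2+\frac{2m_0}{X}\xi_1+\frac{m_0^2}{X^2}\Big).$$
By \eqref{eq:Q}, $\Upsilon$ is affine in $\xi$ with coefficients bounded in $C^\infty([0,1])$, and $\partial_{\xi_2}\Upsilon\approx1$. Also $\Upsilon-\xi_1^2\approx1$ on $O(1)$ squares covering $S$. There the Hessian of $\partial_\zeta\phi$ in $\xi$ is uniformly negative definite.

Since $S$ is $L$-localised, its diameter $\sigma$ in the variable $\xi$ is $O(\lambda rL^2X^{-2})$. Thus
$$\Lambda\sigma^2\les L^4\delta w^{2-2k}\Lambda^{-1}\les L^{10}.$$
Lemma \ref{lem:dec} now shows that the average over $z\in J$ of the fourth power of the $L^4(\T^2)$ norm is $\lea\alpha^4\kappa_\ft$. Multiplying by $r^2|J|$ completes the proof.
\end{proof}

\section{Proof of the Strichartz estimates}\label{sec:proof}

\subsection{Estimates on boxes}
Put $Y_w=(\lambda w^{k-1})^{1/2}$, so that $Y=r^{1/2}\delta^{-1/4}Y_w$. A subset of a class is a \textit{cell of width $H$}, where $H\le w^kY_w$, if across it $\mu$ varies by $O(Y_w)$ and $c$ varies by $O(H/\lambda)$. Cells are the sets on which the Bohr-Sommerfeld rule is affine up to a bounded error. Near caustics and poles a box is longer than a cell.

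\begin{lemma}\label{lem:boxcell}
Cutting $\ftau$ into intervals of length $\lambda Y_w$ divides a box into $O(r^{-1/2}\delta^{-1/4})$ cells of width $H=w^kr^{1/2}\delta^{1/4}Y_w$.
\end{lemma}

\begin{proof}
On a box, $\tau=(Q_p(z_0)+m^2)/\rho(z_0)$ varies by $O(\lambda Y/r)$. This gives the number of parts. On one part, $c^2=\rho(z_0)-Q_p(z_0)/\tau$ varies by
$$O\big(XY\lambda^{-2}+X^2Y_w\lambda^{-3}\big)=O(rH/\lambda).$$
This suffices if $c\ges r$ at some point of the part. Otherwise $Q_p(z_0)\approx\lambda^2r^2$, which forces $w,\delta\approx1$ and $H\approx Y$. Then $c=m/\mu$ varies by $O((Y+rY_w)/\lambda)=O(H/\lambda)$.
\end{proof}

\begin{lemma}\label{lem:quant}
Let $S$ be an $L$-localised cell, and assume $n\ge L^\ve$ if $k=2$. There are affine coordinates $\xi=\xi(\ftau,m)$, bounded on $S$, and numbers $\nu_p\in\Z+\frac12$ such that
\begin{equation}\label{eq:quant}
\nu_p=(\text{affine function of }\xi)+\Phi(\xi)+O(Y_w^{-2}),
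\end{equation}
with $\Phi$ bounded in $C^\infty$. The $\xi$-diameter of $S$ is $O(L^7/Y_w)$, and a square of side $Y_w^{-1}$ contains $O(1)$ points of $S$. If $\M$ is prolate, the Hessian of $\Phi$ is uniformly negative definite.
\end{lemma}

\begin{proof}
Let $B$ be the action function \eqref{eq:B}. As a function of $(\tau,m)$, the quantity $\mu B(c)$ has Hessian
\begin{equation}\label{eq:hess}
\mu^{-1}B''(c)\,(dm-c\,d\mu)^2-\mu^{-1}\big(B(c)-cB'(c)\big)\,d\mu^2,\qquad d\mu=\frac{d\tau}{2\mu}.
\end{equation}
Fix a point of $S$, and mark its parameters with the subscript $0$. Put $\xi_1=(\ftau-\tau_0)/(\lambda Y_w)$.

Suppose that $k=1$, or that $w\ge w_0$ for the constant $w_0$ of Theorem \ref{thm:BS}. Then $Y_w^2\approx\lambda$, and we put $\xi_2=(m-m_0)/Y_w$. Theorem \ref{thm:BS}(a) gives \eqref{eq:quant}. The Hessian is negative definite in the prolate case, because $B''=-\Theta'/\pi$ and $B-cB'\approx1$.

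Suppose that $k=2$ and $w<w_0$. Put
$$\xi_2=\frac{m-m_0-c_0(\ftau-\tau_0)/2\mu_0}{w^2Y_w}.$$
The numerator is $\mu(c-c_0)+O(w)$, and $wY_w=n^{1/2}$, so $\xi_2$ is bounded on $S$. We apply Theorem \ref{thm:BS}(b) with so many terms that the error is at most $Y_w^{-2}=w^2/n$. This is possible because $n\ge L^\ve$ and $w\ge L^{-3}$. Replacing $\tau$ by $\ftau$ costs another $O(Y_w^{-2})$. The variables $e$ and $h$ of that theorem satisfy
$$e=e_0+n^{-1/2}l_1(\xi)+O(n^{-1}),\qquad h^{-1}=h_0^{-1}+n^{1/2}l_2(\xi)+O(1),\qquad h_0^{-1}\approx n,$$
with bounded linear forms $l_1,l_2$ and errors measured in $C^\infty$. Hence the leading term $m+h^{-1}F_0(e)=\mu B(c)$ is affine up to a function bounded in $C^\infty$. The other terms have second and higher derivatives $O(1/n)$. Finally $B(c)=c+w^3F_0(e)$, and $F_0$ is close to a positive multiple of $e^{3/4}$. So $B''\approx-w^{-5}$ and $B-cB'\approx w^{-1}$, and \eqref{eq:hess} is comparable to $-|d\xi|^2$.

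In both cases the diameter bound follows from $L$-localisation. On a square of side $Y_w^{-1}$, $m$ takes $O(1)$ values, and for each of them $\tau$ varies by $O(Y_w^2)$. Such a square contains $O(1)$ points by \eqref{eq:gap}.
\end{proof}

\begin{lemma}\label{lem:cell}
Let $S$ be an $L$-localised cell of width $H$.
\begin{enumerate}[(i).]
\item If $\M$ is prolate, then $\kappa(S)\lea1$.
\item If $k=1$, then $\kappa(S)\les1+H$, whether or not $\M$ is prolate.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume first that Lemma \ref{lem:quant} applies, and put
$$G(s)=\Big\|\sum_{p\in S}b_pe^{is\nu_p}e_p\Big\|_{L^4(\T^2)}^4,\qquad\|b\|_{\ell^2}=1.$$
If $e_{p_1}e_{p_2}=e_{p_3}e_{p_4}$, then $\nu_1+\nu_2-\nu_3-\nu_4$ is a bounded integer, by \eqref{eq:quant}. Thus $G$ is a nonnegative trigonometric polynomial of bounded degree. For every positive integer $P$, it follows that
\begin{equation}\label{eq:average}
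G(0)\les\frac1{2\pi}\int_0^{2\pi}G(s)\,ds=\frac1{2\pi P}\int_0^{2\pi P}G(s)\,ds.
\end{equation}

(i). Take $P\approx Y_w^2$. For $s\le2\pi P$ the error in \eqref{eq:quant} is removed by a Taylor expansion, and the affine part only translates the sum. Apply Lemma \ref{lem:dec} with $\phi=\zeta\Phi$ and $\Lambda=2\pi P$. It decouples the sum into squares of side $Y_w^{-1}$ with a loss $L^{O(\ve)}$. Each square has $O(1)$ points, so $G(0)\lea1$.

It remains to treat $k=2$ and $n<L^\ve$, where $\ve$ is small. Let $W=1-\rho$, and let $E_i(\tau)$ be the $i$th eigenvalue of $-\partial_z^2+\tau W$ on $L^2(dz)$. Then $S$ lies on $O(n)$ of the curves $m^2=\tau-E_i(\tau)$, and the triangle inequality reduces us to one curve. For real $\tau\approx\lambda^2$ we have $E_i\les\lambda$, and $E_i$ is at distance $\ges\lambda^{2/3}$ from the rest of the spectrum; see \S\ref{sec:BS}. The normalised eigenfunction $\psi$ satisfies
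$$E_i^2=\|\psi''\|^2+\tau^2\|W\psi\|^2+2\tau\int W\psi'^2-\tau\int W''\psi^2,$$
so $\|W\psi\|^2\les\lambda^{-2}$. First and second order perturbation theory give $|E_i'|\les\lambda^{-1}$ and $|E_i''|\les\lambda^{-2-2/3}$. Hence $d^2\tau/dm^2\approx1$ along the curve. Each product $e_{p_1}e_{p_2}$ therefore has $O(1)$ such representations, and $\kappa\les1$ on the curve.

(ii). Cut $S$ according to the integer part of $m-c_0\ftau/2\mu_0$, which equals $\mu(c-c_0)$ plus a constant, up to $O(1)$. This produces $O(1+H)$ parts, and on each of them $c$ varies by $O(1/\lambda)$. By \eqref{eq:flat} we may assume that $S$ is one such part, and we choose the base point in it. Theorem \ref{thm:BS}(a) gives
$$\nu_p=B'(c_0)m+\big(B(c_0)-c_0B'(c_0)\big)\mu+O(1/\lambda).$$
Consider a quadruple contributing to the average in \eqref{eq:average}. Its alternating sums of $m$ and of $\nu$ vanish, and that of $\mu^2$ is $O(1)$. Hence $\mu_1+\mu_2-\mu_3-\mu_4=O(1/\lambda)$, and then $(\mu_1-\mu_3)(\mu_1-\mu_4)=O(1)$. A unit interval of $\mu$ contains $O(1)$ points of $S$. So $(p_1,p_2)$ determines $(p_3,p_4)$ up to $O(1)$ choices, and the average is $O(1)$.
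\end{proof}

\begin{prop}\label{prop:kappa}
If $k=1$, then $\kappa_\ft\les w\lambda^{1/2}$. If $\M$ is prolate, then
\begin{equation}\label{eq:kappa}
\kappa_\ft\lea r^{-1/2}\delta^{-1/4},\qquad\text{and}\qquad\kappa_\ft\lea r^{-1/2}\delta^{-1/4}\min(1,L^{1/2}r)\ \text{ when }\lambda=L.
\end{equation}
\end{prop}

\begin{proof}
Combine \eqref{eq:flat} with Lemmas \ref{lem:boxcell} and \ref{lem:cell}. For $k=1$, note that $H=(nr)^{1/2}\delta^{1/4}\ges1$. This proves everything except the improvement for $\lambda=L$ and $r\le L^{-1/2}$.

In that case $m\les L^{1/2}$. Since $B$ is smooth and even, Theorem \ref{thm:BS}(a) gives
$$\nu_p^2=B(0)^2\tau+B(0)B''(0)m^2+O(1).$$
An integer of size $O(L^2)$ has $\lea1$ representations as a sum of two squares. So $\kappa\lea1$ for each fixed $m$. A box contains $O(Y)=O(L^{1/2}r^{1/2}\delta^{-1/4})$ values of $m$, and we conclude by \eqref{eq:flat}.
\end{proof}

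\subsection{Proof of the upper bounds in Theorem \ref{thm:general}}
Take $L=\lambda$. By \eqref{eq:decomp} and Propositions \ref{prop:piece} and \ref{prop:kappa},
$$\|u_\ft\|_{L^4}^4\lea e^{-\gamma j}\lambda^{1/2}.$$
There are $O(\log^3\lambda)$ choices of $(w,r,\delta)$, so \eqref{eq:L4} follows.

Now let $u$ and $v$ be normalised solutions of frequencies $N\ge L$. We begin with a reduction that is valid for both values of $k$. Multiply $uv$ by a Schwartz function of $t$ which is at least $1$ on $[0,1]$ and has compactly supported Fourier transform. Cut the spectrum of $u$ into rectangles of size $L^2\times L$. The corresponding products have finitely overlapping Fourier supports in $(t,\theta)$. We may therefore assume that
\begin{equation}\label{eq:window}
\tau=\tau_0+O(L^2),\qquad m=m_0+O(L)\qquad\text{on the spectrum of }u.
\end{equation}

If $N\le L^2$, then H\"older's inequality and \eqref{eq:L4} give $\|uv\|_{L^2}\lea(NL)^{1/8}\le L^{3/8}$. If $N>L^2$, then $u(t)$ is an $O(N^{-1})$ quasimode of $-\tau_0^{-1}\Delta-1$. By the factorisation argument of \cite{KTZ} and \cite[Sections 2 and 3]{GHT}, it is a finite sum of terms, each bounded in $L^\infty_{x_1}L^2_{x_2}$ in some chart, plus an error $O(N^{-1})$ in $L^2$. The error is harmless, since $|v|\les L$. Sobolev embedding in $x_2$ gives
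$$\|u(t)v(t)\|_{L^2(\M)}\les1+\|v(t)\|_{W^{1/4+\ve,4}(\M)}.$$
Applying \eqref{eq:L4} to $(1-\Delta)^{1/8+\ve/2}v$ again gives $\|uv\|_{L^2}\lea L^{3/8}$.\qed

\subsection{Proof of the upper bound in Theorem \ref{thm:bilinear}}
We keep \eqref{eq:window}, and we use primes for quantities belonging to $v$. We must show that $\|uv\|_{L^2}^4\lea L^{2/(k+1)}$.

The spectrum of $v$ meets $O(\log L)$ classes. If $k=1$, so does that of $u$, because $1-c^2$ is $\ges1/N$ and varies by $O(L/N)$. If $k=2$, there are $O(\log L)$ classes with $w\ge L^{-3}$, and we postpone the union of the others to Case 2c. So let $u$ have $L$-localised spectrum in the class $(N,w)$, and let $v$ have spectrum in the class $(L,w')$.

For any function $G$, the Cauchy-Schwarz inequality on each $J$, together with \eqref{eq:decomp}, \eqref{eq:piece}, and \eqref{eq:kappa}, gives
\begin{equation}\label{eq:weight}
\Big(\int|u_\ft|^2|G|\Big)^2\lea e^{-\gamma j}\,w^{-1}r^{-1/2}\delta^{-1/4}\sup_J\|G\|_{L^2(J)}^2.
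\end{equation}
The supremum is over the intervals occurring in $u_\ft$. We take $G=|v_{\ft'}|^2$ and apply \eqref{eq:piece} to $v$. If an interval $J'$ of $v_{\ft'}$ meets $J$, then $\omega_{J'}\les e^{-\gamma j'}\min(1,r/r')$. Moreover
$$r^{-1/2}\min(1,r/r')\les r'^{-1/2}\min(1,Lr)^{1/2}.$$
Therefore
\begin{equation}\label{eq:P}
\begin{gathered}
\|u_\ft v_{\ft'}\|_{L^2}^4\lea e^{-\gamma(j+j')}\min(1,Lr)^{1/2}\,\cP,\\
\cP=\frac{\min(1,L^{1/2}r')}{ww'r'(\delta\delta')^{1/4}}\,\min(1,x),\qquad x=|J|X'=w\delta\,Lr'w'^k\delta'^{1/2}.
\end{gathered}
\end{equation}
Using $\min(1,x)\le x$, we find
\begin{equation}\label{eq:P1}
\cP\le L\delta^{3/4}.
\end{equation}
So the sums over $j$, $j'$, $r\le L^{-1}$, and $\delta\le L^{-2}$ converge geometrically, uniformly in $N$. The remaining parameters take $O(\log^4L)$ values. It is enough to bound $e^{-\gamma j/2}\cP$ for pairs of labels with intersecting intervals.

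\subsubsection{Case 1: $k=1$}
The bound $\cP\le L$ in \eqref{eq:P1} is the required one.

\subsubsection{Case 2a: $k=2$ and $w\ge L^{-1/3-\ve}$}
We use $\min(1,x)\le x^{1/4}$ and $\delta'\ges(Lr'w'^3)^{-2/3}$ to get
$$\cP\les L^{1/3}w^{-3/4}w'^{-1/4}\,r'^{-2/3}\min(1,L^{1/2}r').$$
If $r'\approx1$, this is $O(L^{2/3+\ve})$, since $w'\ges L^{-1/3}$. If $r'$ is small, then $w'\approx1$, and $J'$ lies in $\{|z|\ge1\}$. An interval $J$ that meets $J'$ has $j+1\ges1/w$, so $e^{-\gamma j/2}w^{-3/4}\les1$. Since $r'^{-2/3}\min(1,L^{1/2}r')\le L^{1/3}$, we obtain $O(L^{2/3})$.

\subsubsection{Case 2b: $k=2$ and $L^{-3}\le w<L^{-1/3-\ve}$}
Here H\"older's inequality alone is not enough, and we use the rapid motion of $u$ along the equator. Note that $m_0\approx N$. In this case and the next we integrate with respect to $dt\,dz\,d\theta$, which only increases $\int|uv|^2$. Write
$$|v|^2=V_0+\partial_\theta V_1,$$
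where $V_0(t,z)$ is the mean of $|v|^2$ in $\theta$, and $V_1$ has mean zero. Let $\eta\in C^\infty_0(\R)$ be nonnegative and equal to $1$ on $[0,1]$. The equation $i\rho u_t+u_{zz}+u_{\theta\theta}=0$ gives
$$\rho\,\partial_t|u|^2+2\partial_z\im(\bar uu_z)+2\partial_\theta\big(m_0|u|^2+\re(\bar u\tilde u)\big)=0,\qquad\tilde u=(D_\theta-m_0)u.$$
Multiply by $\eta V_1$ and integrate. Since $u$ decays exponentially in $z$, we get
\begin{equation}\label{eq:virial}
2m_0\int\eta|u|^2\partial_\theta V_1=-\int\Big(\rho|u|^2\partial_t(\eta V_1)+2\eta\im(\bar uu_z)\partial_zV_1+2\eta\re(\bar u\tilde u)\partial_\theta V_1\Big).
\end{equation}

Let $Z=\{|z|\le L^{-1/3-\ve/2}\}$. Intervals of $u$ that are not contained in $Z$ have $j\ges L^{\ve/2}$, and the spectrum of $u$ has $O(L^3)$ points. By Lemma \ref{lem:radial}, the functions $u$, $\tilde u$, and $N^{-1}u_z$ are $O(L^{-100})$ in $L^2$ outside $Z$. So we may restrict all integrals to $Z$. As $|Z|\ll w'$, every interval of $v$ that meets $Z$ has $r',\delta'\approx1$.

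\noindent\textbf{The mean.} Write $v=\sum_mv_m(t,z)e^{im\theta}$. For fixed $m$, the spectrum of $v_m$ lies in an interval of $\tau$ of length $O(L^2w'^4)$. Intervals of length $Lw'^2Y_{w'}$ cut it into $O(n'^{1/2})$ cells. On $Z$ the radial eigenfunctions of $v$ are $O(w'^{-1/2})$. By \eqref{eq:flat} and Lemma \ref{lem:cell}(i), for $z\in Z$,
\begin{equation}\label{eq:V0}
\|V_0(\cdot,z)\|_{L^2_t}^2\le\Big(\sum_m\|v_m(\cdot,z)\|_{L^4_t}^2\Big)^2\lea w'^{-2}n'^{1/2}=L^{1/2}w'^{-1/2}\les L^{2/3}.
\end{equation}
With $G=\mathbf 1_ZV_0$, the right side of \eqref{eq:weight} is $\lea e^{-\gamma j}\delta^{3/4}L^{2/3}$. Summing over labels gives $\int_Z\eta|u|^2V_0\lea L^{1/3}$.

\noindent\textbf{The oscillating part.} Let $\cP_*$ be the supremum of
$$(ww')^{-1}\delta^{-1/4}\min(1,w\delta Lw'^2)$$
over $n^{-2/3}\les\delta\le1$. Let $u_1,u_2$ be chosen from $u$, $L^{-1}\tilde u$, and $(Nw^2)^{-1}u_z$. Let $v_1,v_2$ be chosen from $v$, $L^{-1}v_\theta$, $(Lw'^2)^{-1}v_z$, and $(Lw'^2)^{-2}Ev$, where $E=-\Delta-D_\theta^2$. Proposition \ref{prop:piece} applies to all of these functions. If $M$ is a bounded Fourier multiplier in $\theta$, then
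$$\|M(\bar v_1v_2)\|_{L^2(J\cap Z)}^2\lea w'^{-1}\min(1,|J|Lw'^2).$$
The Cauchy-Schwarz inequality and \eqref{eq:weight} therefore give
\begin{equation}\label{eq:quad}
\int_Z\eta\,|u_1u_2|\,|M(\bar v_1v_2)|\lea\cP_*^{1/2},
\end{equation}
the sum over $\delta$ being geometric on both sides of its largest term. The same holds with $|\eta'|$ in place of $\eta$. We also have
$$\partial_t|v|^2=-2\partial_\theta\im(\bar vv_\theta)+2\im(\bar vEv).$$
So every term of \eqref{eq:virial} has the form \eqref{eq:quad}. Estimating either directly or through \eqref{eq:virial}, we obtain
$$\Big|\int\eta|u|^2\partial_\theta V_1\Big|^2\lea1+\min(1,R_0+R_1+R_2)^2\,\cP_*,$$
where
$$R_0=\frac LN,\qquad R_1=Lw^2w'^2,\qquad R_2=\frac{L^2w'^4}{N}.$$
Bounding the minimum in $\cP_*$ by the powers $1/2$, $1/4$, and $0$ of its second argument gives
$$\cP_*\les\min\Big(L^{1/2}w^{-1/2},\ \ L^{1/4}w^{-3/4}w'^{-1/2},\ \ n^{1/6}(ww')^{-1}\Big).$$
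Recall that $n=Nw^3\ges1$. Using these three bounds in turn,
$$R_0^{1/6}\cP_*\les L^{2/3}n^{-1/6},\qquad R_1^{3/8}\cP_*\les L^{5/8}w'^{1/4},\qquad R_2^{1/3}\cP_*\les L^{2/3}w'^{1/3}n^{-1/6}.$$
Each is $O(L^{2/3})$. Since $\min(1,R)^2\le R^\beta$ for $0<\beta\le2$, this completes Case 2b.

\subsubsection{Case 2c: $k=2$ and $w<L^{-3}$}
We treat all these classes together. Here $m_0\approx N\ges L^9$, and \eqref{eq:form} gives, for each $t$,
$$\iint|u|^2\,dz\,d\theta\les1,\qquad\iint(1-\rho)|u|^2\,dz\,d\theta\les L^{-12},\qquad\iint|u_z|^2\,dz\,d\theta\les N^2L^{-12}.$$
Bernstein's inequality gives $|v|\les L$, $|v_z|\les L^2$, and $|v_t|\les L^3$. So \eqref{eq:virial} shows that
$$\int\eta|u|^2\partial_\theta V_1=O(L^4/N+L^{-3})=O(1).$$
Finally $V_0(t,z)\le V_0(t,0)+CL^3(1-\rho)^{1/4}$. H\"older's inequality and \eqref{eq:V0} at $z=0$ give $\int\eta|u|^2V_0\lea L^{1/3}$. This proves the upper bound in Theorem \ref{thm:bilinear}.\qed

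\section{Sharpness of the estimates}\label{sec:sharp}
In \S\ref{sec:modes} and \S\ref{sec:standing}, $\M$ is simple of type $k\in\{1,2\}$ and need not be prolate.

\subsection{Equatorial eigenfunctions}\label{sec:modes}
Let $m$ be large, and put $w=m^{-1/(k+1)}$. Let $\varphi$ be the normalised lowest eigenfunction in the sector $\{D_\theta f=mf\}$, with eigenvalue $\tau_m$. Then $q(\varphi)=\tau_m-m^2\approx w^{-2}$. In this sector, \eqref{eq:form} and the one-dimensional Sobolev inequality give
\begin{equation}\label{eq:sob}
\|f\|_{L^\infty}^2\les\big(\|f\|_{L^2}+m^{-1}q(f)^{1/2}\big)\,q(f)^{1/2}.
\end{equation}
So $\|\varphi\|_{L^\infty}^2\les w^{-1}$. By \eqref{eq:form}, at least half the mass of $\varphi$ lies in $\{|z|\le Cw\}$. Hence
$$\|\varphi\|_{L^4}^4\approx w^{-1}=m^{1/(k+1)}.$$
Taking all data equal to $\varphi$ shows that the exponents in Theorem \ref{thm:bilinear} and in \eqref{eq:L4} cannot be lowered.

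\subsection{Standing waves}\label{sec:standing}
\begin{prop}\label{prop:ill}
If $0\le s<\frac1{2k+2}$, then \eqref{eq:NLS} is not uniformly well-posed in $H^s$.
\end{prop}

\begin{proof}
Fix $A_0>0$ and put $A=A_0m^{-s}$. On the unit sphere of $L^2$ in the sector $m$, we minimise
$$\mathcal E(f)=q(f)-q(\varphi)\pm\tfrac12A^2\|f\|_{L^4}^4.$$
Write $f=\beta\varphi+f_1$ with $f_1\perp\varphi$. By \eqref{eq:gap},
$$q(f)-q(\varphi)\approx q(f_1)\ges w^{-2}\|f_1\|_{L^2}^2.$$
By \eqref{eq:sob}, $\|f_1\|_{L^\infty}^2\les wq(f_1)$, and so $\|f\|_{L^4}^4\les w^{-1}+wq(f_1)$. Thus $\mathcal E(f)\ge C^{-1}q(f_1)-Cw^{-1}$ for large $m$, and a minimiser $f$ exists by compactness. We choose its phase so that $\beta\ge0$. Comparison with $\varphi$ gives $q(f_1)\les w^{-1}$. As $m\to\infty$, it follows that
$$\beta\to1,\qquad\|f_1\|_{L^4}=o(\|\varphi\|_{L^4}),\qquad\|f_1\|_{H^s}=o(m^s).$$
The minimiser is a smooth solution of $-\Delta f\pm A^2|f|^2f=\Omega f$ for some real $\Omega$. Pairing this equation with $\varphi$ gives
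$$\Omega=\tau_m\pm A_0^2\,m^{-2s}\|\varphi\|_{L^4}^4\,(1+o(1)).$$
The function $Ae^{-i\Omega t}f$ solves \eqref{eq:NLS}, and $Af=A_0m^{-s}\varphi+o(1)$ in $H^s$.

Take two distinct amplitudes $A_0$ and $A_0'$. The distance in $H^s$ between the two initial data tends to $|A_0-A_0'|$. Since $m^{-2s}\|\varphi\|_{L^4}^4\to\infty$, the time $\pi/|\Omega-\Omega'|$ tends to $0$. At that time the distance between the solutions tends to $A_0+A_0'$. As $A_0'$ may be arbitrarily close to $A_0$, the flow is not uniformly continuous on any time interval.
\end{proof}

\subsection{Examples}
Consider a surface $x_3=\pm F(\varrho)$, where $\varrho^2=x_1^2+x_2^2\le1$. Put $y=\varrho^2$ and $h(y)^2=(1-\varrho^2)(1+F'(\varrho)^2)$. Substituting $y=c^2/(c^2\cos^2\vartheta+\sin^2\vartheta)$, we find
$$\Theta(c)=2\int_c^1\frac{c\,h(\varrho^2)\,d\varrho}{\varrho\sqrt{(\varrho^2-c^2)(1-\varrho^2)}}=2\int_0^{\pi/2}h(y)\,d\vartheta.$$
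Here $\partial_cy\ge0$ and $\int_0^{\pi/2}y\,d\vartheta=\pi c/2$. So $\Theta'\ge\pi\inf h'$.

The surface \eqref{eq:examples} is simple of type $k$, and
$$h(y)^2=1-y+(b/k)^2\,y\,(1-y)^{1/k-1}.$$
For $b>k$,
$$(h^2)'\ge(b/k)^2(1-y)^{1/k-1}-1\ges(1-y)^{1/k-1}\ges h.$$
Hence $\M_{k,b}$ is prolate. This completes the proofs of Theorems \ref{thm:main}, \ref{thm:bilinear}, and \ref{thm:general}.

\section{Appendix: Semiclassical analysis and decoupling}\label{sec:app}

\subsection{Bohr-Sommerfeld rules}\label{sec:BS}
The action function is
\begin{equation}\label{eq:B}
B(c)=|c|+\frac1\pi\int(\rho-c^2)_+^{1/2}\,dz.
\end{equation}
For $0<c<1$, we have $B'=1-\Theta/\pi$ and $B-cB'=\frac1\pi\int_{\{\rho>c^2\}}\rho\,(\rho-c^2)^{-1/2}\,dz$.

\begin{thm}\label{thm:BS}
\textup{(a)} Let $\mathcal C=[-1,1]$ if $k=1$, and let $\mathcal C$ be a compact subinterval of $(-1,1)$ if $k=2$. Then $B$ is smooth on $\mathcal C$. For points of the joint spectrum with $c\in\mathcal C$ and $\mu$ large, there are $\nu_p\in\Z+\frac12$ such that $p\mapsto(m,\nu_p)$ is injective and
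$$\nu_p=\mu B(c)+O(1/\mu).$$

\textup{(b)} Let $k=2$. There is $w_0>0$ with the following property. For $p$ in a class with $w<w_0$ and $n$ large, put $h=(\mu w^3)^{-1}$ and $e=(1-c^2)/w^4$. There are $\nu_p\in\Z+\frac12$ such that $p\mapsto(m,\nu_p)$ is injective and, for every $I\ge1$,
$$\nu_p=m+\sum_{i<I}h^{2i-1}F_i(e)+O_I(h^{2I-1}).$$
The functions $F_i$ depend on $w$ and are uniformly bounded in $C^\infty([2^{-5},2])$. The leading one is
$$F_0(e)=\frac1\pi\int\big(e-w^{-4}(1-\rho(wy))\big)_+^{1/2}\,dy.$$
\end{thm}

For $k=1$, part (a) is the theorem of Colin de Verdi\`ere \cite[\S6]{CdV1}; see also \cite{Bl}. For $k=2$, it is the Bohr-Sommerfeld rule near regular Liouville tori \cite{Ch,VN}, applied to the commuting operators $-\lambda^{-2}\Delta$ and $\lambda^{-1}D_\theta$, whose subprincipal symbols vanish.

Part (b) is the one-dimensional rule to all orders \cite{CdV2}. Indeed, with $z=wy$ the radial equation becomes
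$$-h^2\psi_{yy}+w^{-4}(1-\rho(wy))\psi=e\psi.$$
These single well potentials depend smoothly on $w\in[0,w_0]$ and reduce to $ay^4$ at $w=0$. So the expansion is uniform, and $F_0$ converges in $C^\infty$ to a positive multiple of $e^{3/4}$ as $w\to0$.

We record a consequence. If $p$ lies in the class $(\lambda,w)$ and $(\tilde\tau,m)$ is another point of the joint spectrum, then
\begin{equation}\label{eq:gap}
|\tilde\tau-\tau|\ges\lambda w^{k-1}.
\end{equation}
This follows from Theorem \ref{thm:BS}, except when $k=2$ and $n$ is bounded. In that case it follows because $\tau^{-1/3}E_i(\tau)$ converges to the $i$th eigenvalue of $-\partial_y^2+ay^4$, and these eigenvalues are simple. Here $E_i(\tau)$ is the $i$th eigenvalue of $-\partial_z^2+\tau(1-\rho)$. The same two facts show, for real $\tau$ and $0\le i\le\tau^{1/100}$, that
$$E_i\approx(i+1)^{4/3}\tau^{1/3},\qquad E_{i+1}-E_i\ges\tau^{1/3}.$$

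\subsection{Radial eigenfunctions}\label{sec:radial}
\begin{proof}[Proof of Lemma \ref{lem:radial}]
We drop the subscript $p$. By \eqref{eq:form}, $\int\psi'^2\,dz\le\tau-m^2\approx\lambda^2w^{2k}$. So there is a point $z_*$ with $|z_*|\le\ve_0w$ at which
$$\psi^2+(\lambda w^k)^{-2}\psi'^2\les w^{-1}.$$
Call the part of $I_p$ at distance at least $\ell_p$ from its endpoints the core. By \eqref{eq:Q},
$$\int_{3J}\big(|Q''|Q^{-3/2}+Q'^2Q^{-5/2}\big)\,dz\les\Lambda^{-1}\qquad\text{if }j=0.$$
These bounds form geometric series in $r$ and $\delta$, so the integral over the core is $O(1)$. Apply the Liouville-Green transformation \cite[Chapter 6]{Ol}. It shows that $Q^{1/2}\psi^2+Q^{-1/2}\psi'^2$ varies by at most a bounded factor on the core, and that the Liouville-Green approximation holds on $J$ with relative error $O(\Lambda^{-1})$. If $z_*$ lies in the core, that quantity is $O(\lambda w^{k-1})=O(\alpha^2X)$. This proves the assertions for $j=0$.

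Within $O(\ell_p)$ of a turning point, $|Q|\les\ell_p^{-2}$. So Gronwall's inequality extends the bound $|\psi|+\ell_p|\psi'|\les\alpha$ to that region. If $z_*$ is not in the core, then $n\approx1$, and Gronwall's inequality starting from $z_*$ gives all the bounds so far.

It remains to go beyond the turning points. If $m\ne0$, then $-Q\ges\ell_p^{-2}$ at distance at least $\ell_p$ from $I_p$. The bounded solution and its derivative therefore decay like $e^{-\gamma j}$. If $m=0$, then $\ell_p\approx1$ and $Q\approx e^{-2\dist(z,I_p)}$ outside $I_p$. The Volterra equation
$$\psi(z)=\psi(\infty)-\int_z^\infty(y-z)Q(y)\psi(y)\,dy$$
shows that $\psi\approx\psi(\infty)$ and $|\psi'|\les|\psi(\infty)|$ beyond a bounded distance from $I_p$. So both remain $O(\alpha)$. The other end is treated in the same way.
\end{proof}

\subsection{Decoupling}
For a trigonometric sum $f$ on $\R^2$, let $\|f\|_4^4$ denote the mean value of $|f|^4$. This quantity is invariant under affine changes of the frequencies. For a dyadic square $\beta$, let $f_\beta$ be the part of $f$ with frequencies in $\beta$.

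\begin{lemma}\label{lem:dec}
Let $\phi(\zeta,\xi)$ be a real smooth function on $[0,1]\times[-2,2]^2$ with $\phi(0,\cdot)=0$. Suppose that
$$\nabla_\xi^2\partial_\zeta\phi\le-C_0^{-1},\qquad|\partial_\zeta^i\nabla_\xi^l\phi|\le C_0\quad\text{for }i\le2,\ 2\le l\le100.$$
Let the frequencies of $f$ lie in a subset of $[-1,1]^2$ of diameter $\sigma$, and let $\Lambda\ge1$. Then
$$\int_0^1\big\|e^{\pm i\Lambda\phi(\zeta,D)}f\big\|_4^4\,d\zeta\le C_{\ve,C_0}(1+\Lambda\sigma^2)^\ve\Big(\sum_\beta\|f_\beta\|_4^2\Big)^2,$$
where $\beta$ runs over the dyadic squares of a fixed side comparable to $\Lambda^{-1/2}$.
\end{lemma}

\begin{proof}
We use two elementary facts. The part of the phase that is affine in $\xi$ only translates $f$. A multiplier with bounded derivatives at the scale of a square is bounded in $\|\cdot\|_4$ on sums with frequencies in that square.

Subtracting the affine part on a square of side $\sigma$ and rescaling preserves the hypotheses, and replaces $\Lambda$ by $\Lambda\sigma^2$. So we may take $\sigma\approx1$. Let $K(\Lambda)$ be the best constant over all admissible $\phi$. It is $O(1)$ for bounded $\Lambda$.

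We recall the theorem of Bourgain and Demeter \cite[Theorem 1.1 and \S7]{BD}. Let $\Phi$ have bounded $C^3$ norm and uniformly definite Hessian. If $F$ on $\R^3$ has Fourier support within $R^{-1}$ of the graph of $\Phi$, then
$$\|F\|_{L^4}^2\le C_\ve R^\ve\sum_{\beta}\|F_\beta\|_{L^4}^2,$$
where the squares $\beta$ have side $R^{-1/2}$. Apply this to $e^{is\Phi(D)}f$, multiplied by a cutoff to $|s|\les R$ and by a very wide spatial cutoff, both with compactly supported Fourier transform. For the phases we use, $\|e^{is\Phi(D)}f_\beta\|_4\les(1+|s|/R)^C\|f_\beta\|_4$. Hence
\begin{equation}\label{eq:BD}
\frac1R\int_0^R\|e^{is\Phi(D)}f\|_4^4\,ds\le C_\ve R^\ve\Big(\sum_\beta\|f_\beta\|_4^2\Big)^2.
\end{equation}

Write $U(\zeta)=e^{\pm i\Lambda\phi(\zeta,D)}$. Cut $[0,1]$ into intervals $I$ of length about $\Lambda^{-1/2}$, with left endpoints $\zeta_I$. On $I$, the phase may be replaced by its first order Taylor polynomial at $\zeta_I$, at the cost of a bounded multiplier. Apply \eqref{eq:BD} to $U(\zeta_I)f$, with $R\approx\Lambda^{1/2}$ and $\Phi=\pm\partial_\zeta\phi(\zeta_I,\cdot)$. This decouples into squares $\beta'$ of side about $\Lambda^{-1/4}$. For such squares, $\|U(\zeta)f_{\beta'}\|_4\approx\|U(\zeta_I)f_{\beta'}\|_4$ on $I$. Summing over $I$ by Minkowski's inequality gives
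$$\Big(\int_0^1\|U(\zeta)f\|_4^4\,d\zeta\Big)^{1/2}\le C_\ve\Lambda^\ve\sum_{\beta'}\Big(\int_0^1\|U(\zeta)f_{\beta'}\|_4^4\,d\zeta\Big)^{1/2}.$$
Rescaling each $\beta'$ shows that $K(\Lambda)\le C_\ve\Lambda^{2\ve}K(\Lambda')$ with $\Lambda'\approx\Lambda^{1/2}$. After $O(\log\log\Lambda)$ iterations we obtain $K(\Lambda)\le C_\ve'\Lambda^{5\ve}$.
\end{proof}

\end{document}
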